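\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Gaussian Gabor frames over arbitrary lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

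This paper is concerned with the question which lattices in the
time-frequency space carry a Gabor frame with a Gaussian window. For
$\lambda=(x,\xi)\in\R^{2d}$ and $g\in L^2(\R^d)$ put
$\pi(\lambda)g(t)=e^{2\pi i\xi\cdot t}g(t-x)$. Given a lattice
$\Lambda\subset\R^{2d}$, the system
$\G(g,\Lambda)=(\pi(\lambda)g)_{\lambda\in\Lambda}$ is a {\em frame} if
there are constants $A,B>0$ such that
\[
  A\|h\|^2\le\sum_{\lambda\in\Lambda}|\langle h,\pi(\lambda)g\rangle|^2
  \le B\|h\|^2\qquad\mbox{for all } h\in L^2(\R^d)\ .
\]
By a {\em Gaussian} we mean a function $g_Z(t)=\exp(\pi i\,t\cdot Zt)$,
where $Z$ is a complex symmetric matrix with positive definite imaginary
part. We say that $\Lambda$ {\em carries a Gaussian frame} if
$\G(g_Z,\Lambda)$ is a frame for some $Z$.

A frame with a Schwartz window can exist only if the covolume
$\vol(\Lambda)$ is less than $1$ (see \cite{FK}). For $d=1$,
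Lyubarskii \cite{Lyu} and Seip and Wallst\'en \cite{SW} proved that under
this condition every Gaussian gives a frame. In higher dimension the
existence of windows on a prescribed lattice has been studied in several
function spaces. Windows in $L^2$ exist whenever $\vol(\Lambda)\le1$, by
Han and Wang \cite{HW} for separable lattices and by Bekka \cite{Bek} in
general. Jakobsen and Luef \cite{JL} deduced from Rieffel's work on
noncommutative tori that Schwartz windows exist if $\vol(\Lambda)<1$ and
the symplectic form
\[
  \sigma\bigl((x,\xi),(y,\eta)\bigr)=x\cdot\eta-\xi\cdot y
\]
takes an irrational value on $\Lambda\times\Lambda$. Enstad, Thiel and
Vilalta \cite{ETV} gave a criterion for the remaining lattices. These
results do not produce Gaussians. Work on Gaussians, in turn, has mostly
kept the window fixed and imposed conditions on the lattice:
Gr\"ochenig and Lyubarskii \cite{Gro,GL} treat complex lattices, and Luef
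and Wang \cite{LW} show that $\vol(\Lambda)<d!/d^d$ suffices if an
associated complex torus has no proper subvarieties of positive
dimension.

Here we fix the lattice and look for the Gaussian. The answer is governed
by the number
\[
  s(\Lambda)=\inf\{\,\sigma(\lambda,\mu)\mid
     \lambda,\mu\in\Lambda,\ \sigma(\lambda,\mu)>0\,\}\ .
\]
It vanishes unless $\sigma|_\Lambda$ is a real multiple of an integral
form (Lemma \ref{small}). If $s=s(\Lambda)$ is positive, then a symplectic
transformation takes $\Lambda$ to
\[
  \Z^d\times s\cdot\diag(k_1,\dots,k_d)\,\Z^d
\]
for unique positive integers $1=k_1|k_2|\cdots|k_d$. We call
$(k_1,\dots,k_d)$ the {\em type} of $\Lambda$. Up to symplectic
transformations and scaling there are thus only countably many lattices
with $s(\Lambda)>0$. For all others the covolume is the only obstruction:

\begin{introthm}\label{thm1}
Let $\Lambda\subset\R^{2d}$ be a lattice.
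\begin{itemize}
\item[\rm(a)] If $s(\Lambda)=0$, then $\Lambda$ carries a Gaussian frame
if and only if $\vol(\Lambda)<1$.
\item[\rm(b)] If $s=s(\Lambda)>0$ and $\Lambda$ is of type
$(k_1,\dots,k_d)$, then $\Lambda$ carries a Gaussian frame as soon as
\[
  \vol(\Lambda)<1-\sum_{j=1}^{d-1}s^jk_1\cdots k_j\ .
\]
\end{itemize}
\end{introthm}

\begin{introcor}\label{cor2}
Fix $d$ and $\eps>0$. All lattices in $\R^{2d}$ of covolume at most
$1-\eps$ carry a Gaussian frame, except possibly for lattices of finitely
many types.
\end{introcor}

Exceptions do occur, and one would like to know how dense they can be.
Our second result gives the best possible covolume bound that is valid
for all lattices, together with the extremal case:

\begin{introthm}\label{thm3}
Every lattice $\Lambda\subset\R^{2d}$ with
\[
  \vol(\Lambda)<2^{1-d}
\]
carries a Gaussian frame. Among the lattices of covolume $2^{1-d}$ there
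is, up to symplectic transformations, exactly one that does not, namely
$\Z^d\times(\frac12\Z)^{d-1}\times\Z$.
\end{introthm}

The closest earlier result comes from algebraic geometry. Ito \cite{Ito}
proved that a general polarized abelian variety of dimension $d$ is
projectively normal if the polarization has at least $2^{2d-1}$
independent sections and is not of type $(2,4,\dots,4)$. He does so by
specializing to a flag of abelian subvarieties of prescribed degrees. The
case $s(\Lambda)>0$ of Theorem \ref{thm3} is the counterpart of his
theorem for Gabor frames, and we use the same idea. What allows us to
reach all lattices is the observation that the degrees of a flag can be
adjusted one at a time for an arbitrary real symplectic form
(Lemma \ref{adjust}).

The extremal lattice is one of a family in which the obstruction is the
symmetry of the window:

\begin{introthm}\label{thm4}
Let $\Lambda\subset\R^{2d}$ be a lattice with $s(\Lambda)\ge\frac12$ whose
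type is not $(1,\dots,1)$.
\begin{itemize}
\item[\rm(a)] If $s(\Lambda)=\frac12$, then $\G(g,\Lambda)$ is not a frame
for any even or odd Schwartz function~$g$.
\item[\rm(b)] If $s(\Lambda)>\frac12$, then $\G(g,\Lambda)$ is incomplete
for every Gaussian $g$.
\end{itemize}
\end{introthm}

For odd windows, obstructions of this kind were found by Lyubarskii and
Nes \cite{LN} and by Faulhuber \cite{Fau}. Together with \cite{JL},
part (b) shows that in every dimension $d\ge2$ there are lattices which
carry a frame with a Schwartz window while all Gaussian systems over them
are incomplete. One can take the type $(1,\dots,1,2)$ and an irrational
value of $s(\Lambda)$ between $\frac12$ and $2^{-1/d}$.

In an appendix we show that for many types Theorem \ref{thm4} accounts
for all exceptions:

\begin{introcor}\label{cor5}
Let $\Lambda$ be of type $(k_1,\dots,k_d)$, where $k_{d-1}$ is a power of
two (possibly $1$) and $1<k_1\cdots k_d\le2^d$. Then $\Lambda$ carries a
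Gaussian frame if and only if
\[
  \vol(\Lambda)<2^{-d}\,k_1\cdots k_d\ .
\]
\end{introcor}

We do not determine the critical covolume of every individual type. For
the types not covered here our results show that it lies between
$2^{1-d}$ and $1$, and that for fixed $d$ it tends to $1$ as
$k_d\to\infty$.

\medskip\noindent{\it Notation and Conventions.}
Since the case $d=1$ is classical, we assume $d\ge2$ from now on. The
following standard facts will be used.

(M) For $S\in\Sp_{2d}(\R)$ there is a unitary operator $\mu_S$ on
$L^2(\R^d)$ such that $\mu_S\pi(\lambda)\mu_S^{-1}$ equals
$\pi(S\lambda)$ up to a factor of modulus one. It acts bijectively on
Schwartz functions and on tempered distributions, and it preserves
parity. Up to constant factors these operators permute the Gaussians
transitively \cite[Chap.~4]{Fol}. So all our statements are invariant
under symplectic transformations of $\Lambda$.

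(B) Identify $(x,\xi)\in\R^{2d}$ with $z=x-i\xi\in\C^d$, and let
$g_0(t)=2^{d/4}e^{-\pi|t|^2}$. The Bargmann transform $h\mapsto F$ is an
injective map from tempered distributions to entire functions, with
$|\langle h,\pi(z)g_0\rangle|=|F(z)|e^{-\pi|z|^2/2}$. It maps $L^2(\R^d)$
unitarily onto the space $\F_d$ of entire functions with
$\|F\|^2=\int|F(z)|^2e^{-\pi|z|^2}dz<\infty$ \cite[Sect.~1.6]{Fol}.

(L) If $\Gamma\subset\C$ is a lattice of covolume less than $1$, then
$\sum_{z\in\Gamma}|F(z)|^2e^{-\pi|z|^2}\asymp\|F\|^2$ for $F\in\F_1$
\cite{Lyu,SW}. The same holds, with the same constants, for every
translate of $\Gamma$.

Here $\asymp$ means that each side is bounded by a constant multiple of
the other.

\section{Frames from flags of sublattices}

In this section we prove Theorem \ref{thm1}, Corollary \ref{cor2} and the
existence part of Theorem \ref{thm3}. For vectors $v_1,\dots,v_{2j}$ in a
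real symplectic space, let $[v_1,\dots,v_{2j}]$ denote the Pfaffian of the
matrix $(\sigma(v_a,v_b))$. It is multilinear and alternating in the
$v_a$. By the {\em profile} of a basis $e_1,f_1,\dots,e_d,f_d$ of
$\Lambda$ we mean the sequence
\[
  P_0=1,\qquad P_j=\bigl|[e_1,f_1,\dots,e_j,f_j]\bigr|
  \quad(1\le j\le d)\ .
\]
Its last term is always $\vol(\Lambda)$. The basis is called
{\em symplectic} if all products other than $\sigma(e_j,f_j)$ and
$\sigma(f_j,e_j)$ vanish. Our source of frames is the following criterion,
which is proved by the variable-by-variable argument used for complex
lattices in \cite{Gro,GL}.

\begin{proposition}\label{flag}
If $\Lambda$ has a basis whose profile satisfies
$P_0>P_1>\dots>P_d$, then $\Lambda$ carries a Gaussian frame.
\end{proposition}

\begin{proof}
Let $W_j$ be the real span of $e_1,f_1,\dots,e_j,f_j$. As $P_j\ne0$, it
is a symplectic subspace. The planes $W_j\cap W_{j-1}^\perp$ are therefore
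symplectic and mutually orthogonal with respect to $\sigma$. By (M) we may
assume that they are the coordinate axes of $\C^d$, so that
$W_j=\C^j\times\{0\}$. The Pfaffian $P_j$ does not change if $e_j$ and
$f_j$ are modified by elements of $W_{j-1}$. Hence the $j$-th coordinates
of $e_j$ and $f_j$ generate a lattice $\Gamma_j\subset\C$ of covolume
\[
  P_j/P_{j-1}<1\ .
\]

We show by induction on $d$ that every lattice in $\C^d$ of this
triangular shape satisfies
$\sum_{z\in\Lambda}|F(z)|^2e^{-\pi|z|^2}\asymp\|F\|^2$ on $\F_d$. In one
variable this is (L). In general, the projection $\Lambda'$ of $\Lambda$
to the last $d-1$ coordinates is a lattice of the same shape, and the
fibre of $\Lambda$ over $z'\in\Lambda'$ is a translate $\Gamma_1+u(z')$.
For $F\in\F_d$ all the functions $F(\cdot,z')$ and $F(w,\cdot)$ lie in
$\F_1$ and $\F_{d-1}$ respectively, by the mean value inequality. Using
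first (L) and then the induction hypothesis, we get
\begin{align*}
  \sum_{z\in\Lambda}|F(z)|^2e^{-\pi|z|^2}
  &=\sum_{z'\in\Lambda'}e^{-\pi|z'|^2}
    \sum_{w\in\Gamma_1+u(z')}|F(w,z')|^2e^{-\pi|w|^2}\\
  &\asymp\int_\C e^{-\pi|w|^2}
    \sum_{z'\in\Lambda'}|F(w,z')|^2e^{-\pi|z'|^2}\,dw
  \ \asymp\ \|F\|^2\ .
\end{align*}
By (B) this says that $\G(g_0,\Lambda)$ is a frame.
\end{proof}

So the problem is to find bases with decreasing profile. We now show:

\begin{theorem}\label{exist}
The lattice $\Lambda$ carries a Gaussian frame in each of the following
cases. In {\rm(b)} and {\rm(c)} we assume $s=s(\Lambda)>0$ and denote the
type by $(k_1,\dots,k_d)$.
\begin{itemize}
\item[\rm(a)] $s(\Lambda)=0$ and $\vol(\Lambda)<1$.
\item[\rm(b)] $\sum_{j=1}^d s^jk_1\cdots k_j<1$.
\item[\rm(c)] $\vol(\Lambda)\le2^{1-d}$, unless $s=\frac12$ and the type is
$(1,\dots,1,2)$.
\end{itemize}
\end{theorem}

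Since $\vol(\Lambda)=s^dk_1\cdots k_d$, Theorem \ref{thm1} follows from
(a), (b) and the necessity of the condition $\vol(\Lambda)<1$. Theorem
\ref{thm3} follows from (a), (c) and Theorem \ref{thm4}(a).

\begin{proof}
(a), (b). In both cases $\Lambda$ has a basis whose profile $(p_j)$
consists of positive numbers with
\begin{equation}\label{sum}
  p_1+\dots+p_d<1\ .
\end{equation}
In case (a) this follows from Lemma \ref{small}(b) below, because
$p_d=\vol(\Lambda)<1$. In case (b) we take the symplectic basis of Lemma
\ref{small}(a), for which $p_j=s^jk_1\cdots k_j$.

Put $t_j=1-p_1-\dots-p_j$, so that $t_0=1$. By Lemma \ref{adjust}(a) there
is another basis, whose profile satisfies
\[
  t_j\le P_j<t_{j-1}\qquad(1\le j<d)\ .
\]
Then $P_0>P_1>\dots>P_{d-1}$, and \eqref{sum} gives
$P_{d-1}\ge t_{d-1}>p_d=P_d$. So Proposition \ref{flag} applies.

(c) Put $a_j=1/(sk_j)$, so that $a_1\ge\dots\ge a_d$. Define numbers $x_j$
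and $m_j$ recursively by $m_0=1$ and
\begin{equation}\label{greedy}
  x_j=a_jm_{j-1},\qquad
  m_j=\mbox{the largest integer strictly less than } x_j\ .
\end{equation}
We first note that, whatever the covolume is,
\begin{equation}\label{crit}
  \mbox{$\Lambda$ carries a Gaussian frame if $x_j>1$ for
  $1\le j\le d$.}
\end{equation}
Indeed, the $m_j$ are then positive. Lemma \ref{adjust}(b), applied to the
symplectic basis, yields a basis with $P_j=m_jp_j$ for $j<d$. As
$p_j/p_{j-1}=1/a_j$, we have $P_j/P_{j-1}=m_j/x_j<1$ for $j<d$, and
$P_d/P_{d-1}=1/x_d<1$.

Now let $q_j=2^{-j}a_1\cdots a_j$. The hypothesis on the covolume says
that $q_d\ge\frac12$. Since the $a_j$ are non-increasing,
\begin{equation}\label{qj}
  q_j\ge q_d^{\,j/d}>\tfrac12\qquad(1\le j<d)\ .
\end{equation}
If $x_j>1$, then $x_j\le m_j+1\le2m_j$, with equality throughout only for
$x_j=2$. Hence
\begin{equation}\label{step}
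  x_{j+1}\ge\tfrac12a_{j+1}x_j\ ,
\end{equation}
and this is strict unless $x_j=2$. Starting from $x_1=2q_1$, we see from
\eqref{qj} and \eqref{step} by induction that $x_j\ge2q_j$ for all $j$.
Thus $x_j>1$ for $j<d$, and $x_d\ge1$.

If $x_d>1$ we are done by \eqref{crit}. If $x_d=1$, then equality holds
in \eqref{step} for all $j<d$. So $x_j=2$ and $m_j=1$ for $j<d$, which
gives $(a_1,\dots,a_d)=(2,\dots,2,1)$. This is the excluded case.
\end{proof}

It remains to prove the two lemmas. In the first of them no rationality
is assumed.

\begin{lemma}\label{adjust}
Let $e_1,f_1,\dots,e_d,f_d$ be a basis of $\Lambda$ whose profile $(p_j)$
has only positive terms.
\begin{itemize}
\item[\rm(a)] For any positive real numbers $t_1,\dots,t_{d-1}$ there is a
basis of $\Lambda$ whose profile satisfies $t_j\le P_j<t_j+p_j$ for
$1\le j<d$.
\item[\rm(b)] If the given basis is symplectic, then for any positive
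integers $m_1,\dots,m_{d-1}$ there is a basis of $\Lambda$ with
$P_j=m_jp_j$ for $1\le j<d$.
\end{itemize}
\end{lemma}

\begin{proof}
For integers $m_1,\dots,m_{d-1}$ put
\[
  f'_j=m_jf_1-f_{j+1}\quad(1\le j<d),\qquad f'_d=f_1\ .
\]
Then $e_1,f'_1,\dots,e_d,f'_d$ is again a basis of $\Lambda$. For $j<d$,
linearity in the last argument gives
\begin{align*}
  [e_1,f'_1,\dots,e_j,f'_j]
  ={}&m_j\,[e_1,f'_1,\dots,e_{j-1},f'_{j-1},e_j,f_1]\\
   &-[e_1,f'_1,\dots,e_{j-1},f'_{j-1},e_j,f_{j+1}]\ .
\end{align*}
The first bracket on the right contains $f_1$, so we may replace each
$f'_i$ in it by $-f_{i+1}$. Up to order and signs its entries are then
$e_1,f_1,\dots,e_j,f_j$, so its value is $\pm p_j$. The second bracket,
say $r_j$, depends only on $m_1,\dots,m_{j-1}$. Thus
\[
  P_j=|\pm m_jp_j-r_j|\ .
\]
Choosing $m_1,m_2,\dots$ in this order, we can place each of the numbers
$\pm m_jp_j-r_j$ in the interval $[t_j,t_j+p_j)$. This proves (a). If the
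basis is symplectic, then $f_{j+1}$ is orthogonal to all other entries of
the second bracket. So $r_j=0$, and (b) follows.
\end{proof}

\begin{lemma}\label{small}
\begin{itemize}
\item[\rm(a)] If $s=s(\Lambda)>0$, then $\Lambda$ has a symplectic basis
with $\sigma(e_j,f_j)=sk_j$ for positive integers
$1=k_1|k_2|\cdots|k_d$.
\item[\rm(b)] If $s(\Lambda)=0$, then for every $\eps>0$ there is a basis
whose profile satisfies $0<p_j<\eps$ for $1\le j<d$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $V\subset\R$ be the finite-dimensional $\Q$-vector space spanned
by the values of $\sigma$ on $\Lambda\times\Lambda$. Approximating the
inclusion $V\to\R$, we find a $\Q$-linear map $\ell_0:V\to\Q$ such that
$\ell_0\circ\sigma$ is non-degenerate on $\Lambda_\Q=\Lambda\otimes\Q$.
Let $\ell:V\to\Q$ be any $\Q$-linear map, and write
$\ell\sigma(\lambda,\mu)=\ell_0\sigma(T\lambda,\mu)$ with an endomorphism
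$T$ of $\Lambda_\Q$.

For $0\ne\lambda\in\Lambda$ the subgroup
$\sigma(\lambda,\Lambda)\subset\R$ is discrete, because $s>0$, and hence
cyclic. So $\ell\sigma(\lambda,\cdot)$ is a multiple of the non-zero
functional $\ell_0\sigma(\lambda,\cdot)$. In other words, every non-zero
vector is an eigenvector of $T$. Thus $T$ is a scalar, and $\ell$ is a
multiple of $\ell_0$. This shows that $\dim V=1$.

Consequently $\sigma|_\Lambda$ is $c$ times a primitive integral form, for
some $c>0$. The elementary divisor theorem for alternating forms gives a
symplectic basis with $\sigma(e_j,f_j)=ck_j$ and $1=k_1|\cdots|k_d$.
Clearly $c=s$.

(b) We first show, by induction on $d\ge1$, that every lattice of covolume
$v$ in a symplectic space of dimension $2d$ has a basis with
\begin{equation}\label{hermite}
  0<p_j\le v^{j/d}\qquad(1\le j\le d)\ .
\end{equation}
For $d=1$ there is nothing to prove. For $d\ge2$ choose a basis $e_1,f_1$
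of a primitive sublattice of rank two such that
$0<p_1=\sigma(e_1,f_1)\le v^{1/d}$. If $s(\Lambda)>0$ this is possible by
(a). If $s(\Lambda)=0$, then $p_1$ can even be taken arbitrarily small,
since passing from a sublattice of rank two to its saturation divides the
symplectic product by the index.

Let $W$ be the real span of $e_1$ and $f_1$. The projection of $\Lambda$
to $W^\perp$ along $W$ is a lattice of covolume $v/p_1$. Choose a basis of
it by the induction hypothesis and lift it to $\Lambda$. Together with
$e_1,f_1$ we obtain a basis of $\Lambda$ with
\[
  0<p_j\le p_1\Bigl(\frac v{p_1}\Bigr)^{\frac{j-1}{d-1}}
  =p_1^{\frac{d-j}{d-1}}\;v^{\frac{j-1}{d-1}}\ .
\]
The right hand side is at most $v^{j/d}$, which proves \eqref{hermite}.
For $j<d$ it tends to zero with $p_1$, which proves (b).
\end{proof}

\begin{corollary}
Let $0<\eps<1$. If $\vol(\Lambda)\le1-\eps$ and $\Lambda$ carries no
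Gaussian frame, then $s(\Lambda)>0$ and the type of $\Lambda$ satisfies
\[
  k_1\cdots k_d\le\Bigl(\frac{d-1}\eps\Bigr)^{d(d-1)}\ .
\]
\end{corollary}

\begin{proof}
By Theorem \ref{exist} we have $s=s(\Lambda)>0$ and
$p_1+\dots+p_{d-1}\ge\eps$, where $p_j=s^jk_1\cdots k_j$. The sequence
$\log p_j$ is convex, with $p_d<1$ and $p_1=s<1$. Hence
$p_j\le s^{1/(d-1)}$ for $1\le j<d$. It follows that
$s\ge(\eps/(d-1))^{d-1}$, and it remains to note that
$k_1\cdots k_d\le s^{-d}$.
\end{proof}

This proves Corollary \ref{cor2}.

\section{The parity obstruction}

We turn to the proof of Theorem \ref{thm4}. By (M) it suffices to consider
the lattice
\[
  \Lambda_0=\Z^d\times\tfrac12K\Z^d,\qquad K=\diag(k_1,\dots,k_d),
  \quad k_d\ge2\ ,
\]
and its multiples $r\Lambda_0$, where $r=\sqrt{2s(\Lambda)}$. The statement
then reads:

\begin{theorem}\label{parity}
\begin{itemize}
\item[\rm(a)] If $g$ is an even or odd Schwartz function, then
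$\G(g,\Lambda_0)$ is not a frame.
\item[\rm(b)] If $g$ is a Gaussian and $r>1$, then $\G(g,r\Lambda_0)$ is
incomplete in $L^2(\R^d)$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $g(-t)=\kappa g(t)$ with $\kappa=\pm1$, and put $u=(0,\dots,0,1/k_d)$.
Since $k_d\ge2$, the cosets $u+2\Z^d$ and $-u+2\Z^d$ are disjoint. Let $X$
be their union, and for $y\in X$ set
\[
  c_y=1\quad\mbox{if } y\in u+2\Z^d,\qquad
  c_y=-\kappa\quad\mbox{if } y\in-u+2\Z^d\ .
\]
For $n\in\Z^d$ the reflection $y\mapsto2n-y$ interchanges the two cosets
and multiplies $g(y-n)$ by $\kappa$. Therefore
\begin{equation}\label{vanish}
  \sum_{y\in X}c_y\,\overline{g(y-n)}=0\qquad\mbox{for all } n\in\Z^d\ .
\end{equation}
Let $\Gamma=2K^{-1}\Z^d$ be the lattice dual to $\frac12K\Z^d$. It
contains $2\Z^d$ and $2u$, so $X\subset u+\Gamma$. This means that
\begin{equation}\label{phase}
  e^{2\pi i\eta\cdot y}=e^{2\pi i\eta\cdot u}
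  \qquad\mbox{for all } y\in X,\ \eta\in\tfrac12K\Z^d\ .
\end{equation}

(a) Suppose that $\G(g,\Lambda_0)$ has a lower frame bound $A>0$. Let
$X_R=X\cap[-R,R]^d$, and let $Q$ be a cube centred at the origin which is
so small that its $\Gamma$-translates are disjoint. We test the frame
inequality on
\[
  h=\sum_{y\in X_R}c_y\,\mathbf 1_{y+Q},\qquad
  \|h\|^2=|Q|\cdot\#X_R\ .
\]
By \eqref{phase} we have, for $(n,\eta)\in\Lambda_0$,
\[
  \langle h,\pi(n,\eta)g\rangle=e^{-2\pi i\eta\cdot u}
  \int_Q\sum_{y\in X_R}c_y\,\overline{g(y+t-n)}\;
  e^{-2\pi i\eta\cdot t}\,dt\ .
\]
Parseval's identity on $\R^d/\Gamma$ therefore gives
\[
  A\,|Q|\cdot\#X_R\le\vol(\Gamma)\int_Q\sum_{n\in\Z^d}
  \Bigl|\sum_{y\in X_R}c_y\,\overline{g(y+t-n)}\Bigr|^2dt\ .
\]
The integrand is continuous. Shrinking $Q$ to a point, we obtain
\begin{equation}\label{test}
  A\cdot\#X_R\le\vol(\Gamma)\sum_{n\in\Z^d}
  \Bigl|\sum_{y\in X_R}c_y\,\overline{g(y-n)}\Bigr|^2\ .
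\end{equation}

Let $\rho(n)$ be the distance from $n$ to the boundary of $[-R,R]^d$. If
$n$ lies outside this cube, then the inner sum involves only points with
$|y-n|\ge\rho(n)$. If $n$ lies inside, the same is true after we have used
\eqref{vanish} to replace $X_R$ by $X\setminus X_R$. As $g$ decays
rapidly, the inner sum is in both cases $O((1+\rho(n))^{-d})$, uniformly
in $R$. So the right hand side of \eqref{test} is $O(R^{d-1})$ as
$R\to\infty$. The left hand side grows like $R^d$, and we have a
contradiction.

(b) A Gaussian is even, so the construction applies to it. By
\eqref{vanish} and \eqref{phase}, the non-zero tempered distribution
$f=\sum_{y\in X}c_y\delta_y$ satisfies
$\langle f,\pi(\lambda)g\rangle=0$ for all $\lambda\in\Lambda_0$. Moreover
$|\langle f,\pi(x,\xi)g\rangle|\le\sum_{y\in X}|g(y-x)|$ is bounded on
$\R^{2d}$.

Choose $S\in\Sp_{2d}(\R)$ such that $\mu_Sg$ is a multiple of $g_0$. By
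(M) and (B), the Bargmann transform $F$ of $\mu_Sf$ is a non-zero entire
function with
\[
  F|_{S\Lambda_0}=0\qquad\mbox{and}\qquad|F(z)|\le Ce^{\pi|z|^2/2}\ .
\]
For $r>1$ the function $z\mapsto F(z/r)$ then belongs to $\F_d$ and
vanishes on $rS\Lambda_0$. So $\G(g_0,rS\Lambda_0)$ is incomplete, and
hence so is $\G(g,r\Lambda_0)$.
\end{proof}

\section*{Appendix: Critical covolumes of special types}
\renewcommand{\thesection}{A}
\setcounter{theorem}{0}

We show here that the criterion \eqref{crit} and the obstruction of
Section 2 meet for many types. The following statement is equivalent to
Corollary \ref{cor5}.

\begin{theorem}\label{exact}
Let $\Lambda$ be of type $(k_1,\dots,k_d)$, where $k_{d-1}$ is a power of
two and $1<k_1\cdots k_d\le2^d$. Then $\Lambda$ carries a Gaussian frame
if and only if $s(\Lambda)<\frac12$.
\end{theorem}

\begin{proof}
The condition is necessary by Theorem \ref{thm4}. Suppose that
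$s(\Lambda)<\frac12$, and put $n_j=2^j/(k_1\cdots k_j)$, with $n_0=1$.
Since the $k_j$ are non-decreasing,
\[
  k_1\cdots k_j\le(k_1\cdots k_d)^{j/d}\le2^j\ ,
\]
so $n_j\ge1$ for all $j$. For $j<d$ the number $n_j$ is a power of two,
and hence an integer.

In the recursion \eqref{greedy} we have $a_j>2/k_j$. If
$m_{j-1}\ge n_{j-1}$, then $x_j>n_j$, and for $j<d$ this implies
$m_j\ge n_j$. By induction $x_j>n_j\ge1$ for all $j$, and \eqref{crit}
applies.
\end{proof}

\begin{remark}
As an illustration, consider the types $(1,1,k)$ in dimension $d=3$. Let
$\gamma(k)$ be the largest number such that every lattice of this type
with covolume less than $\gamma(k)$ carries a Gaussian frame. The values
in boldface are exact: for $k=1$ by Proposition \ref{flag}, applied to a
symplectic basis, and for $2\le k\le8$ by Theorem \ref{exact}. The others
are lower bounds, obtained from Lemma \ref{adjust}(b) with
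$(m_1,m_2)=(2,4)$ or $(2,5)$.
\begin{center}
\small
\begin{tabular}{c|cccccc}
$k$&1&2&3&4&5&6\\ \hline
$\gamma(k)$&\bf1&\bf0.25&\bf0.375&\bf0.5&\bf0.625&\bf0.75
\end{tabular}

\medskip
\begin{tabular}{c|cccccc}
$k$&7&8&9&10&11&12\\ \hline
$\gamma(k)$&\bf0.875&\bf1&$\ge0.790$&$\ge0.640$&$\ge0.704$&$\ge0.768$
\end{tabular}
\end{center}
\end{remark}

\end{document}
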